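# The cut-by-curves criterion for overconvergence of $F$-isocrystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a convergent $F$-isocrystal on a smooth variety over a perfect field is overconvergent if its restriction to every curve is overconvergent. This is Conjecture 5.17 of Kedlaya's *Notes on isocrystals*.

## 1. Introduction

Let $k$ be a perfect field of characteristic $p$, and let $X\subset Y$ be an open immersion of $k$-varieties with $X$ smooth. We say that a convergent $F$-isocrystal $E$ on $X$ *extends to* $(X,Y)$ if it comes from the category $F\text{-Isoc}(X,Y)$ of $F$-isocrystals overconvergent along $Y\setminus X$. For $Y$ proper, this means that $E$ is overconvergent.

The conjecture [K1, Conjecture 5.17] asserts that overconvergence can be tested on curves. The best previous results known to me each have an extra hypothesis.

* Shiho [S1] proved such a criterion assuming that the underlying bundle with connection already extends to a strict neighbourhood.
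* Grubb, Kedlaya and Upton [GKU] proved it for finite $k$, using companions. They assume that a single dominant morphism to $X$ makes the restrictions to all curves tame.

We remove these hypotheses, and allow any perfect field and any partial compactification.

**Theorem.** *Let $E$ be a convergent $F$-isocrystal on $X$. Suppose that for every smooth locally closed curve $\Gamma\subset X$, with closure $\overline\Gamma$ in $Y$, the restriction $E|_\Gamma$ extends to $(\Gamma,\overline\Gamma)$. Then $E$ extends to $(X,Y)$.*

*If $k$ is finite and $X$ is geometrically irreducible, it suffices to test geometrically irreducible curves.*

The last sentence covers the convention on curves used in [GKU].

**Method.** Parts of our argument resemble Lazda's strategy for local acyclicity [L]: control the irregularity in a family of curves through the variation of radii of convergence, then glue across a punctured tube. In [L] the family is overconvergent to begin with. Here the fibres might overconverge on annuli whose widths tend to zero.

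To exclude this, we construct sections of the convergent family that overconverge on every overconvergent fibre (§3). Together with convexity of radii, they bound the ramification uniformly (§4). We then show that models over the disc spread from fibres to families (§§5–6). Finally, we descend these models from the perfection of the base and glue them to $E$ (§7).

The use of the operator $\psi$ to produce overconvergent vectors goes back to Dwork and Cherbonnier–Colmez. The role of the extreme slope comes from de Jong [dJ2], and the lattice $T$ in §5 is modelled on Blickle's test modules. Belvotagi [B] studies uniform local models when the rank and break are already bounded; we do not use that work.

## 2. Quoted global results

We use de Jong's generically étale alterations [dJ1] and the following facts.

**(Q1)** Restriction from $F\text{-Isoc}(X,Y)$ to convergent $F$-isocrystals on $X$ is fully faithful [K3, Theorem 4.2.1]. If $U\subset X$ is dense open and $E|_U$ extends to $(U,Y)$, then $E$ extends to $(X,Y)$ [K2, Proposition 5.3.7].

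**(Q2)** The category $F\text{-Isoc}(X,Y)$ is Zariski local on $Y$. It is unchanged by proper maps to $Y$ that are isomorphisms over $X$. There is a pushforward along finite flat maps to $Y$ that are étale over $X$ [K1, §2].

**(Q3)** Let $Y$ be smooth and $Y\setminus X$ a strict normal crossings divisor. If the bundle, connection and Frobenius of $E$ extend to a strict neighbourhood, for some lift of the pair and its Frobenius, then $E$ extends to $(X,Y)$. Removing from $Y\setminus X$ a closed set of codimension at least $2$ in $Y$ does not change $F\text{-Isoc}(X,Y)$ [S2, Corollary 2.2, Theorem 3.1].

**(Q4)** Over a finite field, the hypersurfaces meeting a geometrically irreducible subscheme of $\mathbb P^N$ of dimension at least $2$ in a geometrically irreducible divisor have density one [CP].

## 3. Frobenius modules in families

Let $\Lambda$ be a $p$-complete, $p$-torsion-free ring with a Frobenius lift $\sigma$, such that $\Lambda/p$ is a domain. Write $\Lambda_f$ for its completed localization at $0\ne f\in\Lambda/p$. Hats denote $p$-adic completion. Put
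$$
\mathcal O=\bigcup_f\Lambda_f((t))^\wedge,\qquad \mathcal O^+=\bigcup_f\Lambda_f[[t]],\qquad \mathcal K=\mathcal O[1/p],\qquad \mathcal K^+=\mathcal O^+[1/p].
$$
Then $\mathcal K$ is a field with valuation $v$, valuation ring $\mathcal O$ and uniformizer $p$. For $x\neq0$, let $\operatorname{ord}x$ be the $t$-adic order of $p^{-v(x)}x$ modulo $p$. We call elements of $\mathcal K^+$ *regular*. A regular element is a unit of $\mathcal K^+$ exactly when its order is zero.

**Lemma 1.** *Let $H$ be a $\mathcal K^+$-submodule spanning $\mathcal K^n$. If $\operatorname{ord}\det$ is bounded below on bases contained in $H$, then $H$ is free of rank $n$. In particular, $\mathcal K^+$ is a principal ideal domain.*

*Proof.* Choose a basis $b\subset H$ minimizing $\operatorname{ord}\det$, and let $x=\sum f_ib_i\in H$. Split $f_i=f_i^++f_i^-$ into regular and polar parts. If $f_i^-\neq0$, replacing $b_i$ by $x-f_i^+b_i$ multiplies the determinant by $f_i^-$, which has negative order. So all $f_i$ are regular. ∎

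**Lemma 2 (gluing).**

(a) *$\mathrm{GL}_n(\mathcal K)=\mathrm{GL}_n(\mathcal O)\,\mathrm{GL}_n(\mathcal K^+)$.*

(b) *Let $R\subset\Lambda[[t]]$ be a $p$-complete subring containing $t$ and $t$-adically dense modulo $p$. For $U\in\mathrm{GL}_n(\Lambda((t))^\wedge)$, there is $Q\in1+tM_n(\Lambda[[t]])$ such that $UQ$ has entries in $R[1/t]^\wedge$.*

*Proof.* (a) We must show that $\mathrm{GL}_n(\mathcal K^+)$ is transitive on $\mathcal O$-lattices. It suffices to reach every colength-one sublattice of $\mathcal O^n$. Such a sublattice is cut out modulo $p$ by a linear form with regular coefficients, one of them equal to $1$. Elementary matrices and $\operatorname{diag}(p,1,\dots,1)$ therefore suffice.

(b) We have $M_n(\Lambda((t))^\wedge)=M_n(R[1/t]^\wedge)+U\,tM_n(\Lambda[[t]])$. This holds modulo $p$ by density, and then by successive approximation. Apply it to $U$ itself. ∎

Extend $\sigma$ to $\varphi$ on $\mathcal K$ by $\varphi(t)=t^p$. A *$\varphi$-module* is a finite-dimensional $\mathcal K$-space $M$ with a semilinear map $\Phi$ having invertible matrix. We write $F_b$ for this matrix in a basis $b$. A *model* of $M$ is the $\mathcal K^+$-span of a basis $b$ with $F_b\in\mathrm{GL}_n(\mathcal K^+)$. A *$(\varphi,\nabla)$-module* also has a connection $D$ for $t\,d/dt$, with $D\Phi=p\Phi D$. If $b'=bU$, then
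$$
\operatorname{ord}\det F_{b'}=\operatorname{ord}\det F_b+(p-1)\operatorname{ord}\det U.\tag{1}
$$

Until §7, take $\Lambda=W(A)$ with $A$ a perfect domain. When discussing fibres, we fix a Zariski dense set $S$ of points $a:A\to\bar k$. "Almost all $a$" means all $a\in S$ in some nonempty open set. Finitely many elements of $\mathcal K$ can be specialized at almost all $a$, preserving $v$ and $\operatorname{ord}$. An element is regular if almost all its specializations are.

A morphism $\operatorname{Spec}A((t))\to X$ pulls $E$ back to a $(\varphi,\nabla)$-module, by evaluating the isocrystal on $W(A)((t))^\wedge$. This commutes with specialization, and with substitutions in $t$ after the usual Taylor change of Frobenius lift.

Every $x\in M$ is uniquely $\sum_{i=0}^{p-1}t^i\Phi(\psi_ix)$. Put $\psi=\psi_0$, so that $\psi_i=\psi\circ t^{-i}$ and $\psi(\varphi(f)x)=f\psi(x)$. In coordinates, $\psi$ is $x\mapsto\psi(F_b^{-1}x)$. Thus the $\psi_i$ preserve every model. By comparing dimensions, a subspace stable under all $\psi_i$ is $\Phi$-stable.

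**Lemma 3.** *If a submodule $H$ of a model $N$ is stable under all $\psi_i$, then $H$ is a direct summand, and $H$ and $N/H$ are models.*

*Proof.* The saturation $H'$ of $H$ is a $\Phi$-stable summand. The diagonal blocks of an invertible block triangular matrix are invertible, so $H'$ and $N/H'$ are models. Let $\Delta$ be the determinant of $H\to H'$. Since $H\subset\mathcal K^+\Phi(H)$, the element $\varphi(\Delta)$ divides $\Delta$. Hence $\operatorname{ord}\Delta=0$. ∎

**Lemma 4.** *Let $M\ne0$ be a $\varphi$-module. There are integers $h\ge1$ and $c$, an $\mathcal O$-lattice $M^\circ$ stable under $\Psi=p^c\psi^h$, a nonzero row $\xi=(\xi_1,\dots,\xi_d)$ in $M^\circ$, and $G\in tM_d(\mathcal O^+)$ such that*
$$\xi=\Psi(\xi G).$$
*The entries of $\xi$ lie in every model of $M$. For almost all $a$, those of $\xi_a$ lie in every model of $M_a$.*

*Proof.* Apply Dieudonné–Manin over an algebraic closure of $\mathcal O/p$. For suitable $h$, the map $\Phi^h$ becomes diagonal with entries $p^{c_i}$. Put $c=\max c_i$ and $q=p^h$. The operator norm of $\psi^j$ is the norm of the inverse matrix of $\Phi^j$. So the powers of $\Psi$ are bounded and do not tend to zero.

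Consequently $M^\circ=\sum_j\Psi^j(\mathcal O^n)$ is a lattice, and the subspaces $\Psi^j(M^\circ/p)$ stabilize at some $V\neq0$. Let $\bar\xi$ be a basis of $V$. Since $\Psi(V)=V$, we can write $\bar\xi=\Psi(\bar\xi\bar G)$. Localize $A$ once, so that $\Psi,\bar\xi,\bar G$ are defined over it and $\bar\xi$ extends to a basis of $A((t))^n$.

Put $\tau(y)=\Psi(y\bar G)$ for rows $y$ modulo $p$. Then $\operatorname{ord}\tau(y)\ge(\operatorname{ord}y-C)/q$ for a constant $C$. So for any $y$ and large $j$ we have $\tau^jy=\bar\xi Z$, where the pole order of $Z$ is bounded independently of $y$.

Suppose lifts of $\bar\xi,\bar G$ satisfy $\Psi(\xi G)-\xi=p^ly$ with $l\ge1$. Add $p^l\sum_{i<j}\tau^iy$ to $\xi$, and subtract $p^l\bar G\varphi^h(Z)$ from $G$, using lifts with the same pole orders. The new error is $p^l(\tau^jy-\bar\xi Z)=0$ modulo $p^{l+1}$. In the limit we obtain a solution in which $G$ has a finite pole. Replacing $\xi$ by $t^i\xi$ replaces $G$ by $t^{(q-1)i}G$, so we can arrange $G\in tM_d(\mathcal O^+)$.

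Iterating gives
$$
\xi=\Psi^j(\xi G_j),\qquad G_j=G\varphi^h(G)\cdots\varphi^{h(j-1)}(G)\in t^jM_d(\mathcal O^+).\tag{2}
$$
If $N$ is a model, then $\xi G_j$ has entries in $N+p^lM^\circ$ for large $j$. Hence so does $\xi$, for every $l$, and $N$ is $p$-adically closed. The same argument applies to fibres. ∎

Write $D^{[j]}=\binom Dj=t^j(d/dt)^j/j!$. For a $(\varphi,\nabla)$-module with a fixed basis, we have Dwork's estimate
$$
v(D^{[j]}x)\ge v(x)-C(1+\log j)\qquad(j\geq1).\tag{3}
$$
Indeed, $M=\bigoplus_{0\le i<p^l}t^i\Phi^l(M)$, and $D$ acts on the $i$th summand through $i+p^lD$. The operator $\binom{i+p^lD}{j}$ is integral once $l\ge\log_pj+C$. Passing to this decomposition and back loses $O(l)$ in valuation.

## 4. Uniform bounds on ramification

Put $W=W(\bar k)$ and $w_r(\sum c_it^i)=\inf_i(v(c_i)+ri)$. This is concave in $r$, and $w_0=v$. A bounded series is *overconvergent* if $w_r>-\infty$ for some $r>0$. A $(\varphi,\nabla)$-module over $\bar k$ is *overconvergent* if it descends to the field of such series. We always fix one descent.

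We use the following two theorems; see [K4], in particular Theorem 5.4.10.

**(Q5)** (André, Kedlaya, Mebkhout.) An overconvergent module becomes unipotent over the Robba ring of a finite Galois extension $\bar k((s))/\bar k((t))$. The minimal such extension is the *monodromy field*. Its Galois group acts faithfully on the $n$-dimensional space of solutions, allowing logarithms, and commutes with Frobenius.

**(Q6)** (Matsuda, Tsuzuki, Crew.) Let $\beta\geq0$ be the highest upper ramification break of the monodromy field. Let $H_j$ be the matrix of $D^{[j]}$ in an overconvergent basis. Then
$$f(r)=\max\bigl(0,\ \limsup_j-w_r(H_j)/j\bigr)$$
equals $\beta r$ for small $r>0$. Since $f$ is convex, $f(r)\ge\beta r$ wherever the connection matrix converges.

Let $\nu$ be the degree of the monodromy field. Lift the inclusion of fields to $t=g(s)=s^\nu u(s)$ with $u\in W[[s]]^\times$. Put $\mathcal O'=W((s))^\wedge$ and $M'=M\otimes\mathcal O'$. The operators $\varphi,\Phi,\psi,D$ extend, since $\mathcal O'/\mathcal O$ is étale. The functions $\operatorname{ord}$ and $w_r$ extend by giving $s$ weight $1/\nu$.

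Put $\theta=sg'/g\in W[[s]]$, $D_s=\theta D$ and $\delta=\operatorname{ord}\theta$. The formula for the different in terms of upper ramification groups gives $\delta\le\beta$.

There is a second Frobenius lift $\varphi'$, with $\varphi'(s)=s^p$. The corresponding Frobenius $\Phi'$ is overconvergent, and Taylor's formula gives
$$
\Phi'=\sum_j\eta^j\,\Phi\circ D^{[j]},\qquad \Phi=\sum_j\eta'^j\,\Phi'\circ D^{[j]}.\tag{4}
$$
Here $\eta=\varphi'(t)/t^p-1$ and $\eta'=t^p/\varphi'(t)-1$ both lie in $pW[[s]]$. The next lemma is a normalized local form of Kedlaya's semistable reduction on curves.

**Lemma 5.** *Let $M$ be overconvergent over $\bar k$, with a lattice $M^\circ$. Then $M^\circ\otimes\mathcal O'$ has an overconvergent basis $\mathbf e$ spanning a $D_s$-stable model of $(M',\Phi')$, such that the matrix of $\Phi$ has constant determinant.*

*Proof.* Over the Robba ring, there is a basis in which $D_s$ is constant nilpotent, and hence $\Phi'$ is constant. Its transition matrix to an overconvergent basis is invertible on some annulus $\rho\le|s|<1$. Use it to glue trivial bundles on $|s|\le\rho$ and $|s|\ge\rho$. The resulting bundle on $\mathbb P^1$ is algebraic, hence trivial on $\mathbb A^1$.

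A trivialization differs from the first basis by a matrix invertible on the open unit disc. It differs from the second by a matrix invertible on $\rho\le|s|<\infty$. In this trivialization, the matrices of $D_s$ and $\Phi'$, and the inverse of the latter, are therefore analytic and bounded on the disc. So they are regular. Lemma 2(a) adjusts the basis to the lattice.

Write $\det\Phi'=\lambda u_1$ with $\lambda$ constant and $u_1\in1+sW[[s]]$. Multiplying one basis vector by $\prod_{j\geq0}\varphi'^j(u_1)$ makes $\det\Phi'=\lambda$. The coefficient $z$ of $D_s$ on $\det\mathbf e$ then satisfies $z=p\varphi'(z)$, so $z=0$. Formula (4) for $\det M'$ gives $\det\Phi=\lambda$. ∎

**Proposition 6.** *Let $M$ be a $(\varphi,\nabla)$-module over $\mathcal K$. If $M_a$ is overconvergent for almost all $a$, then the highest breaks $\beta_a$ are bounded for almost all $a$.*

*Proof.* We induct on the rank. Choose $M^\circ,\Psi,\xi$ by Lemma 4. On each $M_a'$, take coordinates in the basis $\mathbf e$ of Lemma 5 for $M_a^\circ$. Put
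$$r_a=\frac1{4p(1+\beta_a)}.$$
Constants $C$ may change from line to line but are independent of $a$ and $j$.

*Step 1: the connection.* For $r\delta\le1$ and $j\ge1$, we claim
$$
w_r(D^{[j]}x)\ge w_r(x)-2jr\delta-C(1+\log j),\tag{5}
$$
with $C=0$ when $x$ is a function.

The substitution $t\mapsto t(1+T)$ corresponds to $s\mapsto s(1+\Xi)$, where $T=\theta\Xi+O(\Xi^2)$ has coefficients in $W[[s]]$. Inverting this series gives $\Xi\in(T/\theta^2)\,W[[s,T/\theta^2]]$. Since $\sum T^jD^{[j]}=\sum\Xi^jD_s^{[j]}$, the operator $D^{[j]}$ maps $s^iW[[s]]^n$ into $\theta^{-2j}s^iW[[s]][1/p]^n$.

On functions, no denominator in $p$ occurs. In general that denominator is bounded by (3) for $M^\circ$ and the Leibniz rule. Also $w_r(\theta^{-1})\ge-r\delta$. Grouping the terms of $x$ by $p$-adic valuation proves (5).

*Step 2: the operator $\psi$.* Let $r\le r_a$. The first formula in (4), together with (3), shows that the regular matrix of $\Phi'$ has valuation at least $-C$. The second formula, (5), and $2pr\delta\le1/2$ then give $w_r(F_{\mathbf e})\ge-C$. The determinant of $F_{\mathbf e}$ is a constant whose valuation is independent of $a$. Hence $w_r(F_{\mathbf e}^{-1})\ge-C$.

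For functions $y$, the identity $\varphi\psi=p^{-1}\sum_{\zeta^p=1}\sum_j(\zeta-1)^jD^{[j]}$ and (5) give $w_r(\varphi\psi y)\ge w_r(y)-1$.

By (4) and (5), $w_r(\varphi y-\varphi'y)\ge w_{pr}(y)+1/2$. So a term of least weight in $y$ gives a term of the same weight and valuation in $\varphi y$. Apply this to the sum of the terms of $y$ of valuation at most $l$, for each $l$. It follows that $w_{pr}(y)\ge w_r(\varphi y)$, even if $y$ is not known to overconverge.

Since $\psi$ acts in coordinates by $x\mapsto\psi(F_{\mathbf e}^{-1}x)$, we obtain
$$
w_{pr}(\psi x)\ge w_r(x)-C\qquad(x\in M_a',\ r\le r_a).\tag{6}
$$

*Step 3: uniformly bounded sections.* Let $\mathcal C$ be the set of $x\in M$ such that $w_{r_a}(x_a)$ is bounded below for almost all $a$. By (5), (6) and concavity, it is stable under $D$, $\psi$ and $t^{\pm1}$.

We claim that $\mathcal C$ contains the entries of $\xi$. By (6), $w_{r_a}(\Psi x)\ge w_{r_a/p^h}(x)-C$. By concavity, $\Psi$ therefore preserves
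$$\{x\in M_a':v(x)\ge0,\ w_{r_a}(x)\ge-2C\}.$$
This set is $p$-adically closed and contains $W[[s]]^n$. Modulo any power of $p$, the entries of $\xi_aG_{j,a}$ lie in $W[[s]]^n$ for large $j$. Now (2) proves the claim.

Thus $\mathcal C$ spans a nonzero $(\varphi,\nabla)$-submodule $M_1$. Almost all its fibres are spanned by overconvergent vectors, so $M_{1,a}$ and $(M/M_1)_a$ are overconvergent. The highest break of an extension is the maximum of those of its ends. If $M_1\ne M$, we are done by induction.

*Step 4: a common basis.* Otherwise, choose a basis $b\subset\mathcal C$ and write $b_a=\mathbf eU$. Then $w_{r_a}(U)\ge-C$ and $v(U)\geq -C$. For almost all $a$, the valuation of $\det U$ is independent of $a$, and by (1) so is its order.

After dividing by a monomial of bounded weight, $\det U$ has the form $u_2+py$. Here $u_2\in W[[s]]^\times$, $v(y)\ge0$ and $w_{r_a}(y)\ge-C$. By concavity, there is $\epsilon\in(0,1)$, independent of $a$, with $w_{\epsilon r_a}(py)\ge1/2$. Hence $w_{\epsilon r_a}(U^{\pm1})\ge-C$.

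Let $H_j$ be the matrix of $D^{[j]}$ in the basis $b$. By (5), on one open set independent of $j$,
$$w_{\epsilon r_a}(H_{j,a})\ge-Cj.\tag{7}$$

*Step 5: convexity.* Suppose $\beta_a\to\infty$ along a sequence in this open set. Put $r_a'=\epsilon r_a/2$. By (Q6),
$$\liminf_a f_a(r_a')\ge\epsilon/(8p).\tag{8}$$

Fix $j$. Split the series $H_j$ into a part with finite pole order and a tail of valuation at least $Cj$, with $C$ as in (7). By (7) and concavity, the specialized tail has $w_{r_a'}\ge0$. Since $r_a'\to0$, estimate (3) gives
$$\liminf_a w_{r_a'}(H_{j,a})\ge-C(1+\log j).$$

Now fix $l$. By the Leibniz rule, far enough along the sequence $D^{[l]}$ lowers $w_{r'_a}$, in the basis $b_a$, by at most $C(1+\log l)$. Iterating $(d/dt)^l$ gives
$$
f_a(r_a')\le\frac1{p-1}-\frac{v(l!)}l+\frac{C(1+\log l)}l .
$$
The right side tends to zero as $l\to\infty$, contradicting (8). ∎

## 5. Rigidity of polar parts

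For a model $N$, put $P(N)=(N\otimes\mathcal K)/N$, with the supremum norm on polar coefficients in some basis. The pairing $P(N)\times N^\vee\to\mathcal K/\mathcal K^+$ satisfies
$$\psi_i\langle\Phi z,x\rangle=\langle z,\psi_ix\rangle.\tag{9}$$
For a set $I$, let $P_I(N)$ be the space of families in $P(N)$ indexed by $I$ and tending to zero, with the supremum norm.

**Lemma 7.** *Let $A=L$ be a perfect field and $N$ a model. There is $\epsilon>0$ such that any sequence $(z_j)_{j\geq0}$ in $P_I(N)$ satisfying*
$$|z_j-\Phi z_{j+1}|\le\epsilon|z_{j+1}|\quad\text{for all }j$$
*is zero.*

*Proof.* The assertion is unchanged by passing to an equivalent norm. It suffices to prove it for a power of $\Phi$, because $|z_j|\le C|z_{j+1}|$ and $(z_{hj})_j$ satisfies a similar inequality for $\Phi^h$.

Choose a maximal flag of $\Phi$-stable direct summands of $N$. Rescaling an adapted basis by powers of $p$ makes the off-diagonal blocks of $\Phi$ arbitrarily small. So we may assume that $N$ is a direct sum of simple models.

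First let $N$ be simple. Apply Lemma 4 to $N^\vee\otimes\mathcal K$, and let $T_0\subset N^\vee$ be the $W(L)[[t]]$-span of $\xi$. Put
$$q=p^h,\qquad\kappa_1=\psi_{p-1},\qquad\kappa=p^c\kappa_1^h=\Psi\circ t^{1-q}.$$
Then $T_0\subset\kappa(t^qT_0)$. The modules $\kappa^jT_0$ increase and are bounded in $N^\vee$, so they stabilize by noetherianity. Put $T=\sum_{0\le l<h}\sum_j\kappa_1^l\kappa^jT_0$.

We have $\kappa T=T$. Moreover $\kappa^j(tT)=T$ for large $j$, because
$$\kappa^j(t\kappa_1^lT_0)=\kappa_1^l\kappa^j(t^{p^l}T_0)\supset\kappa_1^l\kappa^{j-1}T_0.$$
Replacing $(h,c)$ by a multiple, assume $\kappa(tT)=T$. The module $T[1/p]$ is stable under all $\psi_i$, so it equals $N^\vee$ by Lemma 3 and simplicity.

Let $\operatorname{res}$ denote the coefficient of $t^{-1}$. Then $\|z\|=\sup_{x\in T}|\operatorname{res}\langle z,x\rangle|$ is an equivalent norm on $P_I(N)$. By (9), $\|\Phi^hz\|=\rho\|z\|$ with $\rho=|p|^{-c}$.

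For $z\ne0$, let $d(z)\ge1$ be the least $d$ with $\|t^dz\|<\|z\|$. It is finite, and unchanged by adding an element of smaller norm. Since $\kappa(t^{q(d-1)+1}T)=t^{d-1}T$, we have
$$d(\Phi^hz)\ge q(d(z)-1)+2>d(z).\tag{10}$$

For a direct sum, take a common $h$ and group the summands into blocks with factors $\rho_1<\rho_2<\cdots$. Inequality (10) holds on each block. Suppose a nonzero sequence satisfies $\|z_j-\Phi^hz_{j+1}\|\le\epsilon\|z_{j+1}\|$ with $\epsilon<\rho_1$. Then all late terms are nonzero, and the error is strictly smaller than $\|z_j\|$.

Let $i(j)$ be the first block attaining $\|z_j\|$. For $i=i(j)$ and $i'>i$,
$$\rho_i\|z_{j+1,i}\|=\|z_j\|\ge\rho_{i'}\|z_{j+1,i'}\|.$$
Thus $i(j+1)\le i(j)$, so $i(j)$ is eventually a constant $i$. By (10), the positive integers $d(z_{j,i})$ then decrease strictly forever, which is impossible. ∎

In particular, $\Phi$ has no nonzero fixed point on $P(N)$. The transition matrix between two models satisfies $U=F_1\varphi(U)F_2^{-1}$, so it is regular. Hence **models are unique**, as in de Jong's theorem [dJ2].

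## 6. Spreading models from fibres

**Lemma 8.** *Let $N$ be a model over $\mathcal K^+$ and $\omega\in P(N)$. Suppose $y_a\in P(N_a)$ satisfy $(\Phi-1)y_a=\omega_a$ for almost all $a$. Then some element of $P(N)$ specializes to $y_a$ for almost all $a$.*

*Proof.* We induct on the rank. Apply Lemma 4 to $N^\vee\otimes\mathcal K$. If $c<0$, then $\Phi^j\to0$ in norm on $N$, and $-\sum_j\Phi^j\omega$ works.

Suppose $c\ge0$. Let $H$ be the submodule of those $x\in N^\vee$ for which almost all $\langle y_a,x_a\rangle$ are specializations of one element of $\mathcal K/\mathcal K^+$. It is stable under all $\psi_i$, since
$$\langle y_a,\psi_ix_a\rangle=\psi_i\langle y_a+\omega_a,x_a\rangle.$$

We claim that $H$ contains the entries of $\xi$. On rows over $\mathcal K/\mathcal K^+$, put $\tau(z)=p^c\psi^h(zG)$. As $G_j$ is divisible by $t^j$, we have $\tau^jz\to0$ for every $z$. By (9),
$$
\langle y_a,\xi_a\rangle=\tau\langle y_a,\xi_a\rangle+\omega'_a,\qquad\text{where }\ \omega'=\tau\Bigl\langle\sum_{i<h}\Phi^i\omega,\ \xi\Bigr\rangle .
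$$
So $\langle y_a,\xi_a\rangle$ is the specialization of $\sum_j\tau^j\omega'$, which converges over a single localization of $A$. This proves the claim.

By Lemma 3, $H$ is a nonzero summand and a model. By definition of $H$, the images of the $y_a$ in $P(H^\vee_a)$ come from one element of $P(H^\vee)$. Subtract a lift of it, and apply induction to $\ker(N\to H^\vee)$. ∎

**Proposition 9.** *If almost all fibres of a $\varphi$-module $M$ have models $N_a$, then $M$ has a model.*

*Proof.* We induct on the rank. Put
$$H=\{x\in M:x_a\in N_a\text{ for almost all }a\}.$$
This $\mathcal K^+$-module is stable under $\Phi$ and all $\psi_i$. It is nonzero by Lemma 4. Let $M_1$ be its span. By Lemma 3, $N_a$ induces models of $M_{1,a}$ and $(M/M_1)_a$ for almost all $a$.

For a basis $b\subset H$ of $M_1$, specialization and (1) give $\operatorname{ord}\det F_b\ge0$. So $H$ is free, by (1) and Lemma 1. Stability under $\Phi$ and the $\psi_i$ shows that $H$ is a model of $M_1$. By induction, $M/M_1$ has a model. By uniqueness, both specialize to the models induced by $N_a$.

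In an adapted basis, $\Phi$ has matrix $\begin{pmatrix}F_1&B\\0&F_2\end{pmatrix}$ with $F_1,F_2$ invertible over $\mathcal K^+$. A basis of $N_a$ is given by a matrix $\begin{pmatrix}1&y_a\\0&1\end{pmatrix}$. Therefore, on the fibre at $a$ and modulo regular matrices,
$$F_1\varphi(y_a)F_2^{-1}-y_a\equiv-BF_2^{-1}.$$
Lemma 8 solves this congruence over $\mathcal K$, which gives a model of $M$. ∎

## 7. From the perfection to the variety

**Proposition 10.** *Let $Y$ be smooth, affine and connected, with étale coordinates $x_1,\dots,x_m,t$, the $x_i$ being units. Suppose $Z=\{t=0\}$ is connected, and let $E$ be a convergent $F$-isocrystal on $Y\setminus Z$. Suppose that for a Zariski dense set of $a\in Z(\bar k)$, the pullback of $E$ to the arc $x=x(a)$ through $a$ has a model. Then $E$ extends to $(Y\setminus Z,Y)$ after shrinking $Y$ around the generic point of $Z$.*

*Proof.* We shrink freely. Lift $Y$ and its coordinates to a $p$-complete smooth algebra $R$, with the Frobenius lift raising the coordinates to the $p$th power. Put $\Lambda=R/t$, so that the $t$-adic completion of $R$ is $\Lambda[[t]]$. We may assume $E$ is free over $R[1/t]^\wedge[1/p]$, with Frobenius matrix $F$.

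Let $A$ be the perfection of $\Lambda/p$. The Frobenius-equivariant map $\Lambda\to W(A)$ gives an inclusion $\mathcal K_\Lambda\subset\mathcal K$ of the fields of §3. Put
$$\Lambda_j=\sigma^{-j}\Lambda\subset W(A),\qquad I=(\mathbb Z[1/p]\cap[0,1))^m.$$
Then $W(A)$ is topologically free over $\Lambda_j$ on the monomials $[x]^{\alpha/p^j}$, $\alpha\in I$. The union of the $\Lambda_j$ is dense in $W(A)$.

By Proposition 9, there is $U\in\mathrm{GL}_n(\mathcal K)$ with $F^+=U^{-1}F\varphi(U)\in\mathrm{GL}_n(\mathcal K^+)$. By Lemma 2, after localizing we can take $U\in\mathrm{GL}_n(W(A)((t))^\wedge)$ with entries in $W(A)[t^{\pm1}]^\wedge$. Then $U^{\pm1}$ and $(F^+)^{\pm1}$ are $p$-adic limits of matrices over the rings $\Lambda_j((t))^\wedge[1/p]$.

*Descent.* Let $\iota_1,\iota_2$ be the two maps from $W(A)$ to $B_j=W(A)\widehat\otimes_{\Lambda_j}W(A)$. Put $V_j=\iota_1(U)^{-1}\iota_2(U)$, a matrix over $B_j((t))^\wedge$.

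The ring $B_j$ is topologically free over its first factor, with basis indexed by $I$. Frobenius maps the basis of $B_{j+1}$ to that of $B_j$. Since $\iota_1F=\iota_2F$,
$$V_j=\iota_1(F^+)\,\varphi(V_{j+1})\,\iota_2(F^+)^{-1}.\tag{11}$$

Regard the polar part $z_j$ of $V_j$ as an element of $P_I(N)$. Here $N$ is the model over $\operatorname{Frac}A$ consisting of matrices, with $\Phi(V)=F^+\varphi(V)(F^+)^{-1}$. By the choice of $U$, the norm of $\iota_2(F^+)^{-1}-\iota_1(F^+)^{-1}$ over $B_j$ tends to zero. So (11) gives $|z_j-\Phi z_{j+1}|\le\epsilon_j|z_{j+1}|$ with $\epsilon_j\to0$.

Lemma 7 gives $z_j=0$ for large $j$, and then (11) gives $z_0=0$. Write $U=\sum_\alpha U_\alpha[x]^\alpha$ coefficientwise, with $U_\alpha$ over $\Lambda((t))^\wedge$. We have shown that every $U^{-1}U_\alpha$ is regular.

Thus $H=\mathcal K_\Lambda^n\cap U(\mathcal K^+)^n$ contains all columns of all $U_\alpha$. These span $\mathcal K_\Lambda^n$, since $U$ is invertible. On bases in $H$, $\operatorname{ord}\det$ is at least $\operatorname{ord}\det U$. By Lemma 1, $H$ has a $\mathcal K_\Lambda^+$-basis $b$.

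Now $U^{-1}b$ is regular by definition. So is $b^{-1}U$, because every $b^{-1}U_\alpha$ is. Hence $b$ spans a model over $\mathcal K_\Lambda^+$.

*Gluing.* By Lemma 2 applied to $R\subset\Lambda[[t]]$, after shrinking we can choose $b$ to be a basis of $E$. Then $F_b^{\pm1}$ have entries in
$$R[1/t]^\wedge[1/p]\cap\Lambda[[t]][1/p]=R[1/p].$$
Let $\partial$ be $t\partial_t$ or $x_i\partial_{x_i}$, with connection matrix $\Omega$. Then $\Omega F_b+\partial F_b=pF_b\varphi(\Omega)$. So the polar part of $\Omega$ is fixed by $\Omega\mapsto pF_b\varphi(\Omega)F_b^{-1}$, and it vanishes by Lemma 7.

All these matrices therefore have entries in $R[1/p]$, and (Q3) applies. ∎

## 8. Proof of the theorem

We first record a standard descent argument.

**Lemma 11.** *Let $\pi:Y'\to Y$ be a proper, surjective, generically finite map of integral varieties. Let $X'\subset\pi^{-1}(X)$ be smooth, open and dense. If $\pi^*E$ extends to $(X',Y')$, then $E$ extends to $(X,Y)$.*

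*Proof.* By (Q1) we may shrink $X$. By (Q2) we may replace $Y'$ by the normalization of $Y$ in $k(Y')$. Factor it as $Y'\to Y_s\to Y$, with the first map radicial and the second generically étale.

A power of the Frobenius of $Y_s$ factors through $Y'$. Since $E$ is isomorphic to its Frobenius pullback, its pullback to $Y_s$ extends.

After shrinking $X$ and flattening by a blow-up outside $X$, the map $Y_s\to Y$ is finite flat, and étale over $X$. Then $E$ is a direct summand of a pushforward that extends. The projector extends by (Q1). ∎

We may assume that $Y$ is integral of dimension $m+1\ge2$. Choose a generically étale alteration $Y'\to Y$, with $Y'$ smooth and the preimage of $Y\setminus X$ a strict normal crossings divisor. By Lemma 11, (Q2) and (Q3), it suffices to extend the pullback of $E$ near the generic point of each component $Z$ of this divisor.

Choose a neighbourhood $Y_0$ of that point, with coordinates as in Proposition 10, such that $Y_0\setminus Z\to X$ is étale. Replace $Z$ by $Z\cap Y_0$.

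**Step 1: a dense set of arcs.** Put
$$J=\operatorname{Spec}\mathcal O_Z(Z)[c_{ij}:1\le i\le m,\ j\ge1].$$
It parametrizes the arcs $x_i=x_i(z)+\sum_jc_{ij}t^j$ through points $z\in Z$. The universal arc gives a $(\varphi,\nabla)$-module $M$ over the perfection of $J$. Let $S\subset J(\bar k)$ be the set where $M_a$ is overconvergent.

An arc with finitely many nonzero $c_{ij}$ lies on an algebraic curve, so it belongs to $S$. A function on $J$ involves only finitely many variables. Hence $S$ is dense.

Now suppose that $k$ is finite, $X$ is geometrically irreducible, and only geometrically irreducible curves are tested. Take an arc $\gamma$ with finitely many nonzero $c_{ij}$. Let $y$ be its centre in $Y$, and $V$ an affine neighbourhood of $y$. Choose functions $f_1,\dots,f_m$ on $V$ generating, at its generic point, the ideal of the curve carrying $\gamma$.

The determinant $\det(\partial f_i/\partial x_j)$ is nonzero along $\gamma$. Fix $l$. By Hensel's lemma, if $f_i'\equiv f_i$ modulo a high enough power of $\mathfrak m_y$, then all $f_i'$ vanish on some arc of $J$ congruent to $\gamma$ modulo $t^l$.

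These congruence conditions have positive density. By (Q4), we can choose the $f_i'$ successively to cut out a geometrically irreducible curve in $X\cap V$. The new arc lies in $S$, so $S$ is again dense.

**Step 2: a family of covers.** By Proposition 6, after intersecting $S$ with a nonempty open set, the breaks $\beta_a$ are bounded.

The degrees of the monodromy fields are bounded too. Indeed, the Galois action in (Q5) commutes with Frobenius, so its characteristic polynomials lie over $\mathbb Q_p$. Only finitely many roots of unity have degree at most $n$ over $\mathbb Q_p$. So these finite subgroups of $\mathrm{GL}_n$ have bounded exponent, hence bounded order by Burnside's theorem.

Write the monodromy field as $t=g_a(s)$. The order of $g_a'(s)$ in $s$ is bounded. By Hensel's lemma, after changing $s$ we may take $g_a$ to be a polynomial of degree at most a fixed $N$. Passing to a dense subset of $S$, assume that all $g_a$ have the same order $\nu$.

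There is an integral locally closed subscheme $J'\subset J\times\mathbb A^N$, dominating $J$, in which the marked points $(a,g_a)$ are dense. To see this, choose $J'$ of least relative dimension among those whose marked points have dense image in $J$. Suppose its marked points lay in a proper hypersurface. Over a smaller open subset of $J$, that hypersurface would be a finite union of integral subschemes of smaller relative dimension. One of them would contradict minimality.

Shrink $J'$ so that the coefficient of $s^\nu$ in the universal polynomial $g$ is invertible. Substitute $t=g(s)$ in the universal arc. By Lemma 5, the pullback of $E$ has a model at every marked point. By Proposition 9, after shrinking $J'$, it has a model at *every* $\bar k$-point.

**Step 3: an algebraic cover.** The map $J'\to J$ is dominant and of finite type, so its image contains a nonempty open set. Hence $J'$ has a point over a finite extension of $k(Z)$, lying above the generic point of $Z$, at which only finitely many $c_{ij}$ are nonzero. Spread it out to a map $Z_1\to J'$, with $Z_1$ smooth and generically finite over $Z$.

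Let $Y_1$ be the pullback of the étale map $Y_0\to\mathbb A^{m+1}$ along
$$
Z_1\times\mathbb A^1\to\mathbb A^{m+1},\qquad(z,s)\mapsto\Bigl(x_i(z)+\sum_jc_{ij}\,g(s)^j,\ g(s)\Bigr).
$$
Shrink $Y_1$ around the generic point of its natural copy of $Z_1$ at $s=0$. Étale coordinates on $Z_1$, together with $s$, are coordinates on $Y_1$. The corresponding arcs are the substituted arcs of Step 2. By Proposition 10, the pullback of $E$ extends near the generic point of $Z_1$.

The closure of the image of $Y_1$ in $Y_0$ is irreducible and strictly contains $Z$. So $Y_1\to Y_0$ is dominant, and it is generically finite because the dimensions agree.

**Step 4: descent.** Let $\widetilde Y$ be the normalization of $Y_0$ in a finite normal extension of $k(Y_0)$ containing $k(Y_1)$. One of the divisorial valuations above $Z$ extends that of $Z_1$. So the pullback of $E$ extends near the corresponding point of $\widetilde Y$.

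The automorphism group permutes the valuations above $Z$ transitively. Hence the pullback extends near all of these points. After shrinking $Y_0$ around the generic point of $Z$, Lemma 11 shows that the pullback of $E$ extends to $(Y_0\setminus Z,Y_0)$. This proves the theorem. ∎
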